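\documentclass[11pt,a4paper]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{latexsym}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}

\newcommand{\prf}{{\em Proof}. }
\newcommand{\qed}{\hspace*{\fill}$\Box$}

\newcommand{\IR}{{\mathbb R}}
\newcommand{\IZ}{{\mathbb Z}}
\newcommand{\IQ}{{\mathbb Q}}
\newcommand{\IC}{{\mathbb C}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\kk}{{\cal K}}
\newcommand{\kn}{{\cal N}}
\newcommand{\ko}{{\cal O}}
\newcommand{\NS}{{\rm NS}}
\newcommand{\Lie}{{\rm Lie}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\Large\bf Projective subvarieties and projective fibrations}
\smallskip
\centerline{\Large\bf of compact K\"ahler manifolds}

\bigskip

\bigskip

By Huybrechts' criterion \cite{Huy}, a compact hyperk\"ahler manifold is
projective precisely when it has a line bundle of positive
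Beauville-Bogomolov square. We extend this to a criterion for all
subvarieties and all fibrations of an arbitrary compact K\"ahler manifold $X$.

Let $N\subset H^2(X,\IQ)$ be the smallest Hodge substructure with polarizable
quotient. We show that an analytic subset of $X$, however singular, is
projective if and only if the holomorphic two-forms in $N^{2,0}$ vanish on it
(Thm.\ \ref{sub}). A fibration of $X$ with smooth fibre $F$ is a projective
morphism if and only if these forms vanish on $F$ and some Hodge class on $X$
has non-zero degree on $F$ (Thm.\ \ref{fib}). Thus only the homology class of
the subvariety or of the fibre matters. As an application, $X$ is projective as
soon as it contains a submanifold with ample normal bundle
(Thm.\ \ref{ample}). The main tools are the theorem of Demailly and P\u aun
\cite{DP} and, for fibrations, a theorem of Claudon and H\"oring \cite{CH}.

\bigskip

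\bigskip

\centerline{\bf Projectivity as a property of a homology class}

\bigskip

\noindent
{\bf 1.} Throughout, $X$ is a connected compact K\"ahler manifold of dimension
$n\geq2$ and $V=H^2(X,\IQ)$. Hodge structures and Hodge classes are rational.
For $z\in{\rm U}(1)$ let $\rho(z)$ be multiplication by $z^{p-q}$ on classes of
type $(p,q)$. This action is real and commutes with cup products, pull-backs
and Gysin maps.

For a Hodge structure $W$ of weight two consider the antilinear involution
$\tau(x)=\rho(i)\bar x$ of $W_\IC$. Its fixed space is the real form
$$W^\tau=\{\alpha+\sigma-\bar\sigma~|~\alpha\in W^{1,1}_\IR,~\sigma\in W^{2,0}\}.$$
A {\it polarization} of $W$ is a $\rho$-invariant rational symmetric bilinear
form which is definite on $W^\tau$. Polarizability passes to substructures,
quotients and direct sums. Since $V/(N_1\cap N_2)$ embeds into
$V/N_1\oplus V/N_2$, we have:

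\bigskip

{\it There is a smallest Hodge substructure $N\subset V$ such that $V/N$ is
polarizable. Every morphism from $V$ to a polarizable Hodge structure vanishes
on $N$.}

\bigskip

Let $G\subset{\rm GL}(V)$ be the Hodge group, i.e.\ the smallest algebraic
subgroup defined over $\IQ$ with $\rho({\rm U}(1))\subset G(\IR)$. It is
connected, but need not be reductive. It preserves every rational subspace and
every rational tensor preserved by $\rho$, and $V^G=\NS(X)_\IQ$. In particular,
for every irreducible analytic subset $Z\subset X$ of dimension $d>0$ the
polynomial
$$v_Z(\alpha)=\int_Z\alpha^d$$
on $V_\IC$ is $G$-invariant.

As $\rho(i)\in G(\IR)$, conjugation by $\tau$ preserves $G(\IC)$ and defines a
second real form of $G_\IC$. (This twist is due to Deligne
\cite[\S2]{DelK3}.) Let $\Gamma$ be the identity component of its group of real
points $\{g\in G(\IC)~|~g\tau=\tau g\}$. Then $\Gamma$ acts on $V^\tau$,
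contains $\rho({\rm U}(1))$, and is Zariski dense in $G(\IC)$. We fix a maximal
compact subgroup $M\subset\Gamma$ containing $\rho({\rm U}(1))$. It is connected.

\bigskip

{\it If $W$ is a polarizable subquotient of $V$, then $M$ and $\Gamma$ have the
same image in ${\rm GL}(W^\tau)$. Hence an $M$-invariant vector of $W_\IC$ is
$G$-invariant.}

\bigskip

Indeed, by the Levi and Cartan decompositions of a real algebraic group (see
\cite{Mos} for the latter), $\Gamma$ is generated by $M$ and by elements all of
whose eigenvalues are real and positive. On $W^\tau$ such an element preserves
a definite quadratic form, so it is the identity.

We also need the following form of the Hodge-Riemann relations. It is the
reason for working with $V^\tau$ rather than $V_\IR$.

\bigskip

{\it Let $\alpha$ be a K\"ahler class and $Z\subset X$ an irreducible analytic
subset of dimension $d\geq2$. If $\beta\in V^\tau$ satisfies
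$\int_Z\alpha^{d-1}\beta=0$, then
\begin{equation}\label{HR}
\int_Z\alpha^{d-2}\beta^2\leq0.
\end{equation}
For $Z=X$ equality holds only if $\beta=0$.}

\bigskip

To see this, write $\beta=\beta'+\sigma-\bar\sigma$ with $\beta'$ real of type
$(1,1)$. Then $\int_Z\alpha^{d-1}\beta'=0$ and
$$\int_Z\alpha^{d-2}\beta^2=\int_Z\alpha^{d-2}\beta'^2-2\int_Z\alpha^{d-2}\sigma\bar\sigma.$$
The last integrand is pointwise non-negative. The first term on the right is
non-positive by the Hodge index inequality on a K\"ahler resolution of $Z$,
which extends by continuity to the nef class obtained by pulling back $\alpha$.
The assertion for $Z=X$ is the usual strict form of these inequalities.

\bigskip

\bigskip

\noindent
{\bf 2.} The polynomials $v_Z$ govern the K\"ahler cone $\kk_X$:

\begin{theorem}\cite{DP}---
The cone $\kk_X$ is one of the connected components of
$\{\alpha\in H^{1,1}(X,\IR)~|~v_Z(\alpha)>0\mbox{ for all }Z\}$.
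\end{theorem}

In particular, a nef class on which all $v_Z$ are positive is K\"ahler.
Although $\Gamma$ does not preserve $H^{1,1}(X,\IR)$, this allows us to move
K\"ahler classes by the heat flows of $\Gamma$.

\begin{proposition}\label{flow}---
Let ${\mathfrak a}\subset\Lie(\Gamma)$ be a linear subspace with a scalar
product, both invariant under conjugation by $\rho({\rm U}(1))$. Put
$D=\sum A_i^2$, where $(A_i)$ is an orthonormal basis of ${\mathfrak a}$. If
$\omega\in\kk_X$, then $\omega_s=e^{sD}\omega\in\kk_X$ for all $s\geq0$. Every
accumulation point of $\omega_s$ for $s\to\infty$ is a K\"ahler class
annihilated by ${\mathfrak a}$.
\end{proposition}

\prf The operator $D$ does not depend on the orthonormal basis. So it commutes
with $\rho$ and preserves the space of $\rho$-invariants in $V^\tau$, which is
$H^{1,1}(X,\IR)$.

Let $A\in\Lie(\Gamma)$ and $\alpha\in\kk_X$. Differentiating
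$v_Z(e^{tA}\alpha)=v_Z(\alpha)$ once and twice at $t=0$ gives
$$\int_Z\alpha^{d-1}A\alpha=0\quad{\rm and}\quad
\int_Z\alpha^{d-1}A^2\alpha=-(d-1)\int_Z\alpha^{d-2}(A\alpha)^2,$$
where the last expression is zero for $d=1$. Since $A\alpha\in V^\tau$,
inequality (\ref{HR}) yields
\begin{equation}\label{mono}
\frac{\partial}{\partial s}v_Z(e^{sD}\alpha)\Big|_{s=0}
=-d(d-1)\sum_i\int_Z\alpha^{d-2}(A_i\alpha)^2\geq0.
\end{equation}
Thus no $v_Z(\omega_s)$ decreases as long as $\omega_s$ is K\"ahler. If there
were a first time $s_0$ with $\omega_{s_0}\notin\kk_X$, then $\omega_{s_0}$ would
be nef with $v_Z(\omega_{s_0})\geq v_Z(\omega)>0$ for all $Z$, and hence K\"ahler.
So there is no such time. For the same reason a limit
$\omega_\infty=\lim\omega_{s_k}$ with $s_k\to\infty$ is K\"ahler.

If such a limit exists, the monotone function $v_X(\omega_s)$ converges to
$v_X(\omega_\infty)$. Therefore
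$v_X(e^{sD}\omega_\infty)=\lim_kv_X(\omega_{s+s_k})$ is independent of $s$. Now
(\ref{mono}) and the equality case of (\ref{HR}) show that $A_i\omega_\infty=0$
for all $i$.\qed

\begin{corollary}\label{av}---
For every K\"ahler class $\omega$ the average $\int_Mg\omega\,dg$ is a K\"ahler
class.
\end{corollary}

\prf Take ${\mathfrak a}=\Lie(M)$ and choose $M$-invariant scalar products on
${\mathfrak a}$ and on $V^\tau$. The $A_i$ are skew-symmetric, so $D$ is
symmetric and negative semi-definite with kernel $(V^\tau)^M$. Hence $\omega_s$
converges to the orthogonal projection of $\omega$ onto $(V^\tau)^M$, which is
the average.\qed

\bigskip

\bigskip

\noindent
{\bf 3.} We can now find a K\"ahler class whose irrationality is confined to $N$.

\begin{proposition}\label{rat}---
There is a K\"ahler class $\omega=a_0+\nu$ with $a_0$ integral and $\nu\in N_\IR$.
\end{proposition}

\prf Let $W=V/N$. By Cor.\ \ref{av} there is an $M$-invariant K\"ahler class.
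Its image in $W_\IR$ is $G$-invariant, so it lies in
$W^G\otimes\IR\subset W^{1,1}_\IR$. The projection
$H^{1,1}(X,\IR)\to W^{1,1}_\IR$ is surjective and hence open. The image of
$\kk_X$ therefore meets $W^G\otimes\IR$ in a non-empty open set, and this
contains a rational point. A suitable multiple of a K\"ahler class above that
point has the required form.\qed

\bigskip

This gives the criterion for subvarieties. We say that a holomorphic form
{\it vanishes on} $Z$ if its pull-back to the smooth locus of $Z$ is zero.

\begin{theorem}\label{sub}---
Let $X$ be a compact K\"ahler manifold and $Z\subset X$ a closed analytic
subset. The following conditions are equivalent:

i) Every $\sigma\in N^{2,0}$ vanishes on $Z$.

ii) Every irreducible component of $Z$ is Moishezon.

iii) Some open neighbourhood of $Z$ carries a positive line bundle.

iv) $Z$ is projective.
\end{theorem}

\prf Fix $\omega=a_0+\nu$ as in Prop.\ \ref{rat}. Let $Z_k$ be the components of
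$Z$ and let $j_k:\tilde Z_k\to X$ be embedded resolutions obtained by blowing up
smooth centres. Then $j_k^*\omega-E_k$ is a K\"ahler class for some real
combination $E_k$ of divisor classes.

i) $\Rightarrow$ ii). The Hodge structure $j_k^*N$ has no $(2,0)$-part, so
$j_k^*\nu\in\NS(\tilde Z_k)_\IR$. The integral class
$j_k^*a_0=j_k^*\omega-j_k^*\nu$ is then of type $(1,1)$. Hence the K\"ahler class
$j_k^*\omega-E_k$ lies in $\NS(\tilde Z_k)_\IR$. A small perturbation of it is
rational, and $\tilde Z_k$ is projective by Kodaira's theorem.

ii) $\Rightarrow$ i) and iii). Being K\"ahler and Moishezon, $\tilde Z_k$ is
projective. So $H^2(\tilde Z_k,\IQ)$ is polarizable and $j_k^*N=0$, which proves
i). By mixed Hodge theory the two maps
$$H^2(X,\IQ)\to H^2(Z,\IQ)\quad{\rm and}\quad
H^2(X,\IQ)\to\bigoplus_kH^2(\tilde Z_k,\IQ)$$
have the same kernel (\cite[8.2.7]{Del}; see \cite[\S1]{Fuj} for the K\"ahler
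setting). Thus $N$ restricts to zero on $Z$. As $H^2(Z,\IQ)$ is the direct limit
of the cohomology of the open neighbourhoods of $Z$, the space $N$ restricts to
zero on one of them, say $U$. A K\"ahler form representing $\omega$ then has the
integral class $a_0|_U$ on $U$. It is therefore the Chern form of a hermitian
holomorphic line bundle on $U$.

Finally, iii) $\Rightarrow$ iv) is Grauert's embedding theorem for compact
complex spaces with a positive line bundle \cite{Gra}, and iv) $\Rightarrow$ ii)
is clear.\qed

\begin{corollary}\label{hom}---
If two effective analytic $d$-cycles on $X$ have the same class in
$H_{2d}(X,\IR)$ and one of them has projective support, then so does the other.
\end{corollary}

\prf For $d\leq1$ condition i) always holds. For $d\geq2$ it says that the
non-negative form $\sigma\bar\sigma\omega^{d-2}$ has integral zero over the cycle
for every $\sigma\in N^{2,0}$.\qed

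\bigskip

Let us specialize to a hyperk\"ahler manifold $(X,\sigma)$ with
Beauville-Bogomolov form $q_X$. If $q_X(c_1(L))>0$, then $q_X$ polarizes
$c_1(L)^\perp$, because its signature is $(3,b_2-3)$. So $N=0$, and the case
$Z=X$ of the theorem is Huybrechts' criterion. If $X$ is not projective, the
same case forces $N^{2,0}=\IC\sigma$. Altogether:

\bigskip

{\it An analytic subset $Z$ of a compact hyperk\"ahler manifold $X$ is
projective if and only if $Z$ is isotropic or $X$ has a line bundle $L$ with
$q_X(c_1(L))>0$.}

\bigskip

\bigskip

\noindent
{\bf 4.} A {\it fibration} is a surjective holomorphic map $f:X\to Y$ with
connected fibres onto a normal compact K\"ahler space. It is {\it projective} if
$X$ has an $f$-ample line bundle. Let $Y^\circ\subset Y_{\rm reg}$ be the dense
Zariski open set over which $f$ is a submersion and put
$X^\circ=f^{-1}(Y^\circ)$. By a smooth fibre we mean a fibre over $Y^\circ$. We
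shall use the relative version of Moishezon's theorem:

\begin{theorem}\label{CHthm}\cite[Thm.\ 3.1]{CH}---
A fibration $f$ of a compact K\"ahler manifold which admits an $f$-big line
bundle is projective.
\end{theorem}

A line bundle that is ample on one smooth fibre is relatively ample near that
fibre, and hence $f$-big. Such a line bundle need not exist when the fibres are
projective, as non-algebraic elliptic surfaces show. It turns out that a single
Hodge class accounts for the difference.

\begin{theorem}\label{fib}---
Let $f:X\to Y$ be a fibration of a compact K\"ahler manifold and let $F$ be a
smooth fibre, of dimension $d$. Then $f$ is projective if and only if

a) every $\sigma\in N^{2,0}$ vanishes on $F$, and

b) there is a Hodge class $\gamma\in H^{2d}(X,\IQ)$ with $\int_F\gamma\neq0$.
\end{theorem}

\prf If $L$ is $f$-ample, then a) follows from Thm.\ \ref{sub} and b) holds with
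$\gamma=c_1(L)^d$.

Assume a) and b). For $d=0$ every line bundle is $f$-big, so let $d>0$. By
Thm.\ \ref{sub} the fibre $F$ is projective, and so $N|_F=0$. Hence the class
$a_0$ of Prop.\ \ref{rat} restricts to a rational K\"ahler class $\theta$ on $F$.
Scale $\gamma$ so that $\int_F\gamma=\int_F\theta^d=:c$. By Thm.\ \ref{CHthm} and
the Lefschetz $(1,1)$-theorem, it is enough to extend $\theta$ to a Hodge class
on $X$. For this we only use the classes $a_0$ and $\gamma$. We may therefore
assume that $Y$ is a K\"ahler manifold: blow up $Y$ and $X$ outside $Y^\circ$ and
$X^\circ$, pull back $a_0$ and $\gamma$, and push the resulting Hodge class
forward.

The extension will be singled out by comparing its $d$-th power with $\gamma$.
Write $R^k$ for the local system $R^kf_*\IR$ on $Y^\circ$. If
$x\in H^k(X,\IR)$ and $x|_F=0$, the Leray spectral sequence of
$X^\circ\to Y^\circ$ assigns to $x$ a class
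$$e(x)\in E_\infty^{1,k-1}\subset H^1(Y^\circ,R^{k-1}).$$
In de Rham terms, $x|_{X^\circ}$ is represented by a form in the ideal generated
by the one-forms of $Y^\circ$, and $e(x)$ is given by this form modulo the square
of the ideal. This shows that $e(xy)=e(x)\cdot y|_F$ for every class $y$ of even
degree, where $y|_F$ is viewed as a flat section. It also shows that $e$
commutes with pull-back and fibre integration along proper holomorphic
submersions over $Y^\circ$.

Let $V_1\subset V$ be spanned by $f^*H^2(Y,\IQ)$ and the classes of the prime
divisors contained in $X\setminus X^\circ$. This is a Hodge substructure with
$V_1^{2,0}=f^*H^{2,0}(Y)$. For $x\in V_\IR$ we claim:
\begin{equation}\label{V1}
x\in V_{1,\IR}\quad\Longleftrightarrow\quad x|_F=0\mbox{ and }e(x)=0.
\end{equation}
The right hand side says that $x|_{X^\circ}=f^*b^\circ$ for some
$b^\circ\in H^2(Y^\circ,\IR)$, and this holds for all $x\in V_{1,\IR}$.
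Conversely, if it holds, then $b=c^{-1}f_*(x\gamma)$ extends $b^\circ$ to $Y$.
The class $x-f^*b$ vanishes on $X^\circ$ and so is a combination of divisors in
the complement. This proves (\ref{V1}).

Now let $B=\{a\in V_\IR~|~a|_F=\theta\}$. For $a\in B$ the class $a^d-\gamma$
vanishes on $F$, and we put
$$S=\{a\in B~|~e(a^d-\gamma)=0\}.$$
If $a\in B$ and $x|_F=0$, then $(a+x)^d-a^d=x\sum_{k=0}^{d-1}(a+x)^ka^{d-1-k}$
gives
\begin{equation}\label{aff}
e((a+x)^d-\gamma)=e(a^d-\gamma)+d\cdot\theta^{d-1}e(x).
\end{equation}
By hard Lefschetz, $\theta^{d-1}:R^1\to R^{2d-1}$ is an isomorphism. Let
$\Lambda$ be its inverse. By (\ref{V1}) and (\ref{aff}), any two elements of $S$
differ by an element of $V_{1,\IR}$. We show next that $S$ contains a rational
class and is $\rho$-invariant.

Let $X_2$ be a compact K\"ahler manifold obtained by resolving the closure of
$X^\circ\times_{Y^\circ}X^\circ$ in $X\times X$ without changing this open part.
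Denote its projections to $X$ by $p_1,p_2$. The map
$\Lambda:H^{2d-1}(F,\IQ)\to H^1(F,\IQ)$ is induced by a unique correspondence
$$\pi\in H^1(F,\IQ)\otimes H^1(F,\IQ)\subset H^2(F\times F,\IQ).$$
Like $\theta$, this is a monodromy invariant Hodge class. By the global
invariant cycle theorem (\cite[4.1.1]{Del}, valid for compact K\"ahler manifolds
by \cite[\S1]{Fuj}), every monodromy invariant class on $F\times F$ extends to
$X_2$. So $\pi$ is the restriction of some $\Pi_0\in H^2(X_2,\IQ)$, which need
not be a Hodge class.

For $a\in B$ and any $\Pi\in H^2(X_2,\IR)$ restricting to $\pi$, set
$$\Psi(\Pi,a)=p_{2*}\big(\Pi\cdot p_1^*(a^d-\gamma)\big)\in V_\IR.$$
This class vanishes on $F$, and the compatibilities of $e$ give
\begin{equation}\label{Psi}
e(\Psi(\Pi,a))=\Lambda\,e(a^d-\gamma).
\end{equation}
By (\ref{aff}) and (\ref{Psi}), the rational class
$a_1=a_0-\frac1d\Psi(\Pi_0,a_0)$ belongs to $S$. By (\ref{V1}) and (\ref{Psi}),
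a class $a\in B$ is in $S$ if and only if $\Psi(\Pi,a)\in V_{1,\IR}$, whichever
extension $\Pi$ is used. Since $\theta$, $\pi$ and $\gamma$ are Hodge classes,
$\rho(z)$ preserves $B$, the class $\rho(z)\Pi$ again extends $\pi$, and
$$\Psi(\rho(z)\Pi,\rho(z)a)=\rho(z)\Psi(\Pi,a).$$
As $V_{1,\IR}$ is $\rho$-invariant, so is $S$.

It follows that $\rho(z)a_1-a_1\in V_{1,\IR}$ for all $z$. Therefore the
$(2,0)$-part of $a_1$ lies in $f^*H^{2,0}(Y)$. The map
$x\mapsto c^{-1}f^*f_*(x\gamma)$ is an endomorphism of the Hodge structure $V$
which is the identity on $f^*H^2(Y,\IQ)$. Hence
$$a_1-c^{-1}f^*f_*(a_1\gamma)$$
is a rational class without $(2,0)$-part. It restricts to $\theta$ on $F$.\qed

\bigskip

By part iii) of Thm.\ \ref{sub} and Cor.\ \ref{hom}, condition a) holds as soon
as one fibre of $f$, smooth or not, is Moishezon. If the base and a smooth
fibre are projective, the theorem says that $X$ is projective exactly when b)
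holds. In that situation a Hodge class of non-zero fibre degree thus guarantees
an actual multisection.

\bigskip

\bigskip

\noindent
{\bf 5.} For the application to normal bundles we use a second heat flow.

\begin{proposition}\label{nef}---
If $X$ is not projective, then $N_\IR$ contains a non-zero nef class.
\end{proposition}

\prf Let ${\mathfrak a}\subset\Lie(\Gamma)$ be the ideal of elements acting
trivially on $(V/N)_\IC$. By Section 1 we have
$\Lie(\Gamma)={\mathfrak a}+\Lie(M)$. Choose a $\rho$-invariant scalar product on
${\mathfrak a}$ and apply Prop.\ \ref{flow}. Since $D$ takes values in $N_\IC$,
the K\"ahler classes $\omega_s$ lie in $\omega+N_\IR$. If they are unbounded,
then $\omega_s/\|\omega_s\|$ accumulates at a non-zero nef class in $N_\IR$.

If they are bounded, there is a K\"ahler class annihilated by ${\mathfrak a}$.
Its average over $M$ is K\"ahler and is still annihilated by ${\mathfrak a}$,
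because $M$ normalizes ${\mathfrak a}$. So this average is $\Gamma$-invariant and
lies in $\NS(X)_\IR$. Then $X$ is projective.\qed

\begin{theorem}\label{ample}---
Let $X$ be a compact K\"ahler manifold containing a closed submanifold $Z$ with
$0<\dim Z<\dim X$ whose normal bundle $\kn$ is ample. Then $X$ is projective.
\end{theorem}

\prf We may assume $Z$ connected. It is projective, since $\det\kn$ is ample,
and so $N|_Z=0$. If $X$ is not projective, Prop.\ \ref{nef} gives a nef class
$\eta\neq0$ with $\eta|_Z=0$. Fix a K\"ahler class $\omega$ and a point $x\in Z$.
We shall obtain incompatible bounds for Lelong numbers at $x$.

Let $\mu:\tilde X\to X$ be the blow-up of $Z$ and $E=\mu^{-1}(Z)$. The direct
image of $\ko_E(-kE)$ on $Z$ is $S^k\kn^*$. Let $H$ be an ample line bundle on
$Z$. For small rational $\delta>0$ and all sufficiently divisible $k>0$, the
bundle $S^k\kn\otimes H^{-k\delta}$ is ample, so its dual has no sections. Thus
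$-E|_E+\delta\mu^*H$ is not big. On the other hand $-E|_E+m\mu^*H$ is ample for
large $m$. It follows that $-E|_E$ is not pseudo-effective. As the
pseudo-effective cone is closed, there is a constant $C$ such that
$(2\varepsilon\mu^*\omega-tE)|_E$, with $\varepsilon>0$, can be pseudo-effective
only for $t\leq C\varepsilon$.

Let $T$ be a closed positive current with analytic singularities in the class
$\eta+2\varepsilon\omega$. Write $\mu^*T=t[E]+R$, where $t\geq0$ and $R$ is
positive with polar set not containing $E$. Then $R|_E$ is a positive current
in $(2\varepsilon\mu^*\omega-tE)|_E$. So $t\leq C\varepsilon$, and the mass and
the Lelong numbers of $R|_E$ are $O(\varepsilon)$. Lelong numbers do not
decrease under pull-back or restriction. For $y\in E$ above $x$ we get,
uniformly in $T$,
\begin{equation}\label{Lel}
\nu(T,x)\leq t+\nu(R,y)\leq t+\nu(R|_E,y)=O(\varepsilon).
\end{equation}

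For the opposite bound we use Demailly's mass concentration
\cite[\S6]{Dem2}. Let $\alpha$ be a K\"ahler form in $\eta+\varepsilon\omega$ and
define $\lambda>0$ by $2\lambda^n=\int_X\alpha^n$. Since
$\int_X\alpha^n\geq n\varepsilon^{n-1}\int_X\eta\omega^{n-1}$, we have
$\lambda\geq c\,\varepsilon^{1-1/n}$ with $c>0$ independent of $\varepsilon$.
Take a closed unit coordinate ball $\Delta$ centred at $x$ and write
$\alpha=dd^c\psi$ near $\Delta$, with $dd^c$ normalized so that
$(dd^c\log|z|)^n$ has mass one. The functions
$u_r=\frac\lambda2\log(|z|^2+r^2)$, $r>0$, have Monge-Amp\`ere mass $\lambda^n$
on $\IC^n$. So there are volume forms on $X$ of total mass $\int_X\alpha^n$ which
dominate $(dd^cu_r)^n$ on $\Delta$. By Yau's theorem they can be written as
$(\alpha+dd^c\varphi_r)^n$ with $\alpha+dd^c\varphi_r>0$ and $\sup\varphi_r=0$.
The inequality
$$\psi+\varphi_r\leq u_r+\sup\nolimits_\Delta\psi$$
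holds on $\partial\Delta$, and hence on $\Delta$ by the comparison principle. An
$L^1$-limit of a subsequence with $r\to0$ gives a closed positive current in
$\eta+\varepsilon\omega$ with Lelong number at least $\lambda$ at $x$. By
regularization \cite[Prop.\ 3.7]{Dem1}, it can be replaced by a current with
analytic singularities at an arbitrarily small loss of positivity and of Lelong
numbers. We obtain a current $T$ as above with
$\nu(T,x)\geq\frac c2\varepsilon^{1-1/n}$. For small $\varepsilon$ this
contradicts (\ref{Lel}).\qed

\bigskip

\bigskip

\noindent
{\bf 6.} One might expect the homology class of a subvariety to determine its
algebraic dimension. This is false. Let $A$ be a two-dimensional torus with
$\NS(A)=0$, let ${\cal P}$ be the Poincar\'e bundle on $A\times{\rm Pic}^0(A)$,
and let $X=\IP(\ko\oplus{\cal P})$. The fibres $Z_L=\IP(\ko_A\oplus L)$ of
$X\to{\rm Pic}^0(A)$ are homologous. If $L$ is torsion, a power of the fibre
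coordinate is a non-constant meromorphic function on $Z_L$. If $L$ is not
torsion, the sections of any line bundle on $Z_L$ form a space
$\bigoplus_{j=0}^kH^0(A,L'\otimes L^j)$ with $L'\in{\rm Pic}^0(A)$. This has
dimension at most one, so $Z_L$ has algebraic dimension zero.

Nor can the K\"ahler hypothesis be dropped. In the twistor space of a K3 surface
the fibres over $\IP^1$ are homologous, but only some of them are projective.
Moreover, the twistor lines have ample normal bundle.

\bigskip

\bigskip

\noindent
{\bf 7.} We close by comparing with earlier work. Huybrechts' criterion was
extended to primitive symplectic varieties by Bakker and Lehn \cite{BL}. Chen
\cite{Chen} treats irreducible symplectic manifolds in Fujiki's class
${\cal C}$, under a minimal model hypothesis in dimension greater than four. The
boundary case $q_X(c_1(L))=0$ is the subject of the SYZ theorem \cite{EM,OAI}.
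Our results do not contain that theorem, since they concern subvarieties and
fibrations that are already given.

Projectivity of Lagrangian subvarieties is due to Voisin in the smooth case
(see \cite{Ca2}) and to Lehn \cite{Lehn} in the singular case. Campana
\cite{Ca3} proved that Lagrangian fibrations are locally projective. In these
situations all holomorphic two-forms of $X$ vanish on the subvariety. The
implication ii) $\Rightarrow$ iii) of Thm.\ \ref{sub} follows their pattern,
while Prop.\ \ref{rat} is what makes the condition both necessary and
sufficient. For projective $X$, Cor.\ \ref{av} is Boucksom's result that the
projection of a K\"ahler class to $\NS(X)_\IR$ is K\"ahler
\cite[Thm.\ 1.2.13]{Bou}.

For fibrations with Moishezon base and fibres, Campana \cite{Ca1} characterized
algebraicity of the total space by the existence of a multisection. Besides
Thm.\ \ref{CHthm}, Claudon and H\"oring \cite{CH} proved that
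$H^{2,0}(X)=f^*H^{2,0}(Y)$ suffices for projectivity of a fibration between
K\"ahler manifolds. The final correction by a pull-back in the proof of
Thm.\ \ref{fib} is a variant of their argument.

Oguiso and Peternell \cite[Problem 0.4]{OP} asked how algebraic a compact
K\"ahler manifold must be if it contains a curve with ample normal bundle. Partial
results for threefolds are in \cite{OP,Lin}, and Thm.\ \ref{ample} answers the
question. The vanishing of $\eta$ in its proof is a transcendental version of a
theorem of Ottem \cite{Ott}. Bounds on Lelong numbers in terms of a conormal
bundle that is not pseudo-effective also appear in the work of Ou \cite{Ou}.

\bigskip

\end{document}
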